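\documentclass[oneside,a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HB}{\mathcal{H}_B}
\newcommand{\HW}{\mathcal{H}_W}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}

\title{Circle patterns with prescribed dimer weights in convex polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{KLRR}, weighted planar bipartite graphs with four boundary vertices were realized by circle patterns whose centers form an embedded graph, called a t-embedding, in a given convex quadrilateral. The problem was left open for polygons with more sides. In this paper, we solve it for all convex polygons, by using total curvatures and convex potentials. We prove that a t-embedding exists for all weights and all convex polygons if and only if the graph satisfies a combinatorial condition of Hall type. Under this condition, every complex critical point of a logarithmic potential gives an embedding. The number of embeddings, counted with multiplicity, is the beta invariant of a matroid and depends on neither the weights nor the polygon.

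\medskip
\noindent\textbf{Mathematics Subject Classification (2020):} 52C26, 82B20, 05C10, 52C35
\end{abstract}

\section{Introduction}

Many existence theorems for circle patterns are proved by minimizing a convex potential; see \cite{CdV,BS}. In spherical background geometry the usual potential is not convex. Nie \cite{Nie} overcame this by working with total geodesic curvatures in place of cone angles. These quantities obey linear inequalities coming from the Gauss--Bonnet formula, and they form the gradient of a convex function of logarithmic variables. Ge, Hua and Zhou \cite{GHZ} showed that the gradient flow of this function converges precisely when the inequalities hold.

A different existence problem for circle patterns comes from the dimer model. Here one prescribes, up to gauge equivalence, the distances between the centers of adjacent circles. The graph formed by the centers was introduced by Kenyon, Lam, Ramassamy and Russkikh \cite{KLRR}, and by Chelkak, Laslier and Russkikh \cite{CLR1}, who named it a t-embedding. For graphs with four boundary vertices, t-embeddings in any convex quadrilateral were constructed in \cite[Section 3.3]{KLRR}, and there are typically two of them. For longer boundaries, the underlying algebraic equations were solved under extra assumptions in \cite[Section 3.4]{KLRR}, but it was left open whether one obtains an embedding. The number of solutions was expected to depend only on the graph; see \cite{BNR}.

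Since then, Galashin \cite{Gal1} has proved by total positivity that every nondegenerate weighted graph has some t-embedding. Basok, Laslier and Russkikh \cite{BLR} have given a probabilistic construction. To our knowledge, the existence in a prescribed convex polygon has remained open. The difficulty is that the equations determine the angles around a vertex only modulo $2\pi$, so a solution might fold or branch. In this paper, we exclude this by estimating total curvatures, and we count the solutions with a convex potential.

\subsection{Circle patterns and t-embeddings of a disk}

Let $\Sigma$ be an oriented closed disk. Let $G=(V,E,F)$ be a finite cell decomposition of $\Sigma$ in which each face is bounded by a simple closed curve. We call $G$ a \emph{checkerboard decomposition} if the following hold:
\begin{enumerate}
\item $F$ is the disjoint union of a nonempty set $B$ of black faces and a nonempty set $W$ of white faces, and faces with a common edge have different colors.
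\item Two faces have at most one common edge.
\end{enumerate}
The boundary vertices are $v_1,\dots,v_n$ in counterclockwise order, with $n\geq3$ and indices taken modulo $n$. The boundary edges are $e_j=v_{j-1}v_j$. Along each $e_j$ we attach an auxiliary \emph{outer face}, whose color is opposite to that of the face containing $e_j$. Adding the outer faces to $B$ and $W$ gives the sets $\hat B$ and $\hat W$. Every edge $e$ now lies between a face $b(e)\in\hat B$ and a face $w(e)\in\hat W$, and we orient $e$ so that $w(e)$ is on its left. For $X\subseteq B$ or $X\subseteq W$, let $N(X)$ be the set of faces of the other color, outer faces included, which share an edge with a face in $X$.

The faces in $F$ and the interior edges form a connected plane bipartite graph $\Gamma$, whose bounded faces correspond to the interior vertices of $G$. This is the graph carrying the dimer model. A \emph{weight} is a positive function $\nu$ on the interior edges. In \cite{KLRR}, $G$ is the augmented dual of $\Gamma$, so that all $v_j$ have degree three. We do not need this restriction.

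\begin{defn}
A \emph{t-embedding} of $(G,\nu)$ is an orientation preserving embedding $\phi:\Sigma\to\C$ which sends edges to segments and faces to convex polygons, such that:
\begin{enumerate}
\item At each interior vertex, the angles of the white faces add up to $\pi$.
\item There is $g:F\to(0,\infty)$ such that $\phi(e)$ has length $g(w(e))\nu(e)g(b(e))$ for each interior edge $e$.
\end{enumerate}
We identify t-embeddings which agree on $V$.
\end{defn}

Assign a point of $\C$ to one face, and pass to neighboring faces by reflecting it in the lines of the edges. By the first condition, this gives a well-defined point for each face. The points of the faces around a vertex $v$ lie on a circle centered at $\phi(v)$. Thus a t-embedding is the graph of centers of a circle pattern with the combinatorics of $\Gamma$; see \cite[Section 3.1]{KLRR}.

\subsection{The prescribed boundary problem}

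By a \emph{polygon} we mean a tuple $P=(z_1,\dots,z_n)$ of distinct points of $\C$. We call it \emph{convex} if these points are the vertices of a convex region, in counterclockwise order, with all interior angles less than $\pi$. Given $\nu$ and $P$, we look for t-embeddings with boundary $P$, that is,
$$\phi(v_j)=z_j,\qquad j=1,\dots,n.$$
They will appear as critical points of a holomorphic potential, and therefore have multiplicities. Our main result is the following.

\begin{thm}\label{main}
For a checkerboard decomposition $G$ of a disk, the following three statements are equivalent:
\begin{enumerate}[i.]
\item For any weight $\nu$ and any convex polygon $P$, there is a t-embedding of $(G,\nu)$ with boundary $P$.
\item For some weight $\nu$, there is a t-embedding of $(G,\nu)$.
\item For every nonempty set $X$ contained in $B$ or in $W$,
\begin{equation}\label{hall}
|N(X)|\geq|X|+2.
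\end{equation}
\end{enumerate}
Moreover, if they hold, then for any $\nu$ and any convex $P$ there are exactly $\beta(G)$ t-embeddings with boundary $P$, counted with multiplicity. Here $\beta(G)$ is the positive integer \eqref{beta}, which depends only on $G$. For each $\nu$, all multiplicities equal one when $P$ lies in an open dense set.
\end{thm}

The proof has two parts. First, a Gauss--Bonnet identity for the total curvatures of the faces bounds the boundary angles of any critical point. A convex polygon forces equality in this bound, and equality forces an embedding. Second, the number of critical points does not change when $P$ moves, so we may flatten $P$ to a segment. The potential then becomes strictly convex, and its gradient flow finds all critical points exponentially fast. Following them along a generic path of polygons gives a way to compute all t-embeddings.

This strategy resembles that of \cite{Nie,GHZ}. Several ingredients have other sources. Coulomb gauges are from \cite{KLRR}. Conditions like \eqref{hall}, and the description of t-embeddings by boundary values with prescribed winding, appear in \cite{Gal1,Gal2}. It is noted in \cite{Gal2} that, even for quadrilaterals, it is not enough that each edge lie in a dimer cover. Embeddedness for another boundary condition was proved in \cite[Theorem 4.1]{CLR2}, and our curvature count is related to the proof of Tutte's theorem in \cite{GGT}. The critical points for a flat polygon are described by a theorem of Varchenko \cite{Var}, and their number for a generic polygon follows from \cite{OT}. We do not claim this generic count, whose relevance to t-embeddings was, we believe, first noticed by Galashin. The main new points are that no critical point is lost for any polygon, and that all of them are embeddings when the polygon is convex.

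Section \ref{sec:2} sets up the variational principle and the flow. We prove Theorem \ref{main} in Section \ref{sec:3}. A lemma of linear algebra is postponed to the appendix.

\section{Variational principle}\label{sec:2}

We fix a weight $\nu$ and choose Kasteleyn signs; see \cite{Ken}. That is, we set $\kappa(e)=\pm\nu(e)$ on interior edges, so that the product of the signs at an interior vertex of degree $2m$ is $(-1)^{m+1}$. On boundary edges we set $\kappa(e)=1$. Write $e<f$ if $e$ is an edge of the face $f$, and define
\begin{align*}
\HB&=\Big\{x:\hat B\to\C\ :\ \sum_{e<w}\kappa(e)x(b(e))=0,\ \forall w\in W\Big\},\\
\HW&=\Big\{y:\hat W\to\C\ :\ \sum_{e<b}\kappa(e)y(w(e))=0,\ \forall b\in B\Big\}.
\end{align*}
Both spaces are given by real equations. A pair $(x,y)\in\HB\times\HW$ is called a \emph{Coulomb gauge}. The numbers
\begin{equation}\label{omega}
\omega(e)=y(w(e))\,\kappa(e)\,x(b(e))
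\end{equation}
add up to zero around each face. Hence they are the increments, along the oriented edges, of a map $\phi:V\to\C$, which is unique up to translation. Put $\lambda_j(x)=x(b(e_j))$ and $\mu_j(y)=\pm y(w(e_j))$, with the plus sign if and only if $w(e_j)\in W$. Then
\begin{equation}\label{sides}
L_j:=\phi(v_j)-\phi(v_{j-1})=\lambda_j(x)\mu_j(y),\qquad\sum_{j=1}^n\lambda_j(x)\mu_j(y)=0.
\end{equation}

A \emph{corner} $c=(v,e,e')$ consists of a vertex $v$ and two edges at $v$, such that $e'$ follows $e$ counterclockwise and a face of $F$ lies between them. It has the color of that face. Let $d_c$ and $d_c'$ be the increments of $\phi$ along $e$ and $e'$, directed away from $v$. For a white corner, $d_c=\omega(e)$ and $d_c'=-\omega(e')$. When these are nonzero, their ratio $d_c'/d_c$ equals
\begin{equation}\label{ratio}
q_c(x):=-\frac{\kappa(e')\,x(b(e'))}{\kappa(e)\,x(b(e))},
\end{equation}
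which does not involve $y$. The same formula holds for black corners, with $y(w(\cdot))$ in place of $x(b(\cdot))$. In the product over the white corners at an interior vertex, the values of $x$ cancel. By the choice of signs,
\begin{equation}\label{vertex}
\prod_c q_c=-\prod_c\frac{\nu(e')}{\nu(e)}<0.
\end{equation}

\begin{lem}[\cite{KLRR}]\label{gauge}
Suppose that $\phi:V\to\C$ has nonzero increments, and that the ratios $q_c=d_c'/d_c$ satisfy \eqref{vertex} at every interior vertex. Then $\phi$ comes from a nowhere vanishing Coulomb gauge, which is unique up to $(x,y)\mapsto(tx,y/t)$, $t\in\C\setminus\{0\}$. This applies to every t-embedding of $(G,\nu)$.
\end{lem}

\begin{proof}
Let $\omega$ denote the increments. By \eqref{vertex}, the alternating product of $\omega/\kappa$ around each bounded face of $\Gamma$ is one. So $\omega(e)/\kappa(e)=y(w(e))x(b(e))$ on interior edges, for functions $x,y$ which are unique up to the stated scaling. The boundary edges determine their values on the outer faces. Since the increments add up to zero around each face, $(x,y)$ is a Coulomb gauge. For a t-embedding, the two conditions in the definition give the argument and the modulus in \eqref{vertex}.
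\end{proof}

Until the proof of Theorem \ref{main}, we assume \eqref{hall}. Set $k=|\hat B|-|W|$. Then $|\hat W|-|B|=n-k$, and $2\leq k\leq n-2$ by \eqref{hall}. The next lemma is proved in the appendix.

\begin{lem}\label{linear}
The following statements hold, as do their analogues for $\HW$, $\mu$ and $n-k$:
\begin{enumerate}
\item $\dim\HB=k$, and $\lambda=(\lambda_1,\dots,\lambda_n):\HB\to\C^n$ is injective.
\item For each white corner $(v,e,e')$, the map $x\mapsto(x(b(e)),x(b(e')))$ sends $\HB$ onto $\C^2$.
\item For $S\subseteq\{1,\dots,n\}$, the rank $r(S)$ of the linear forms $\{\lambda_j\}_{j\in S}$ depends only on $G$ and $S$.
\end{enumerate}
\end{lem}

Every face in $\hat B$ is adjacent to a face in $W$. By the second statement, no value $x(b)$ vanishes identically on $\HB$. So nowhere vanishing functions are dense in $\HB$ and in its real part. The same is true for $\HW$.

For a polygon $P$, let $\hat L_j=z_j-z_{j-1}\neq0$. We say that a Coulomb gauge has boundary $P$ if $L_j=\hat L_j$ for all $j$, and then we choose $\phi$ with $\phi(v_j)=z_j$. After scaling, $x$ lies in the affine space
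$$\cA=\{x\in\HB:\lambda_n(x)=1\}.$$
On the part of $\cA$ where no $\lambda_j$ vanishes, we use the logarithmic variables $K_j=\ln\lambda_j(x)$ and define the potential
\begin{equation}\label{potential}
\cE_P(x)=-\sum_{j=1}^{n-1}\hat L_jK_j.
\end{equation}
It is multivalued, but its differential is single-valued and holomorphic. The \emph{multiplicity} of an isolated critical point is the local degree of $d\cE_P$ there. It is a positive integer, and it equals one if the Hessian is nondegenerate.

\begin{lem}\label{critical}
A point $x\in\cA$ is a critical point of $\cE_P$ if and only if there is $y\in\HW$ such that $(x,y)$ has boundary $P$. Such a $y$ is unique.
\end{lem}

\begin{proof}
By \eqref{sides} and Lemma \ref{linear}, $\mu$ is an isomorphism from $\HW$ onto the annihilator of $\lambda(\HB)$ in $\C^n$. So $y$ exists if and only if all $\lambda_j(x)$ are nonzero and
$$\sum_{j=1}^n\hat L_j\frac{\lambda_j(\xi)}{\lambda_j(x)}=0,\qquad\forall\xi\in\HB.$$
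This holds for $\xi=x$, since $\sum_j\hat L_j=0$. For the vectors $\xi$ with $\lambda_n(\xi)=0$, it says that $d\cE_P(\xi)=0$.
\end{proof}

Now let $P$ be \emph{flat}, by which we mean that $\hat L_1,\dots,\hat L_{n-1}$ are positive real numbers. The hyperplanes $\{\lambda_j=0\}$ cut the real part of $\cA$ into open convex \emph{chambers}. Up to a constant, $\cE_P=-\sum_{j<n}\hat L_j\ln|\lambda_j|$ on each chamber. We fix a Euclidean metric on the real part of $\cA$ and consider the flow
\begin{equation}\label{flow}
\frac{\mathrm dx}{\mathrm dt}=-\nabla\cE_P(x).
\end{equation}
The description of the critical points below is Varchenko's \cite{Var}, and the statement on the flow is the counterpart of \cite[Theorem 1.2]{GHZ}. The proof is short, so we include it.

\begin{prop}\label{flat}
Let $P$ be flat. Then $\cE_P$ has exactly one critical point in each bounded chamber, and no other critical point in $\cA$. These critical points are nondegenerate. For any initial value in a bounded chamber, the flow \eqref{flow} exists for all $t\geq0$ and converges exponentially fast to the critical point of that chamber.
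\end{prop}

\begin{proof}
On a chamber, the Hessian in a real direction $\xi\neq0$ with $\lambda_n(\xi)=0$ is
$$\sum_{j<n}\hat L_j\frac{\lambda_j(\xi)^2}{\lambda_j(x)^2}>0.$$
On a bounded chamber, $\cE_P$ tends to $+\infty$ at the boundary. So it is proper and strictly convex, and it has a unique critical point $x^*$. The flow stays in a compact convex sublevel set, on which the Hessian is bounded below by some $a>0$. Hence $\frac{\mathrm d}{\mathrm dt}|x-x^*|^2\leq-2a|x-x^*|^2$.

An unbounded chamber has a direction $\xi\ne0$ such that $\lambda_j(\xi)/\lambda_j(x)\geq0$ for all $j$ and all $x$ in the chamber. Then $d\cE_P(\xi)<0$ on it. Finally, let $x\in\cA$ be any critical point and let $\xi=\operatorname{Im}x$. Since $\lambda_n(\xi)=0$,
$$0=\operatorname{Im}d\cE_P(\xi)=\sum_{j<n}\hat L_j\frac{\lambda_j(\xi)^2}{|\lambda_j(x)|^2}.$$
Thus $\xi=0$, and $x$ is real.
\end{proof}

\section{The proof of the main theorem}\label{sec:3}

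We begin by showing that critical points give embeddings. Arguments of complex numbers are taken in $(-\pi,\pi]$. We need Fenchel's theorem for polygonal curves.

\begin{lem}[see \cite{Mil}]\label{fenchel}
Let $s_1,\dots,s_d\in\C\setminus\{0\}$ be the successive sides of a closed polygonal curve, and suppose that no ratio $s_{i+1}/s_i$ is real. Then its total curvature $\sum_{i=1}^d|\arg(s_{i+1}/s_i)|$ is at least $2\pi$. If equality holds, the curve runs once around a convex polygon, in one of the two directions.
\end{lem}

We call $x\in\HB$ \emph{regular} if, for each white corner $c=(v,e,e')$,
$$I_c(x):=-\kappa(e)\kappa(e')\operatorname{Im}\Big(x(b(e'))\,\overline{x(b(e))}\Big)\neq0.$$
Regular points are dense by Lemma \ref{linear}. For regular $x$, the angle $\theta_c=\arg q_c(x)$ satisfies $0<|\theta_c|<\pi$ and has the sign of $I_c(x)$. For $w\in W$, the vectors $\kappa(e)x(b(e))$, $e<w$, taken in counterclockwise order, are the sides of a closed curve. Its total curvature is
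$$T_w=\sum_{c\text{ in }w}(\pi-|\theta_c|).$$
Let $A_v$ be the sum of $|\theta_c|$ over the white corners at $v$. Let $V_0$ and $E_0$ be the sets of interior vertices and interior edges. There are $|E_0|+|\hat B|-|B|$ white corners, and $|V_0|=|E_0|-|B|-|W|+1$ by Euler's formula. This gives the Gauss--Bonnet identity
\begin{equation}\label{GB}
\sum_{w\in W}(T_w-2\pi)+\sum_{v\in V_0}(A_v-\pi)+\sum_{j=1}^nA_{v_j}=(k-1)\pi.
\end{equation}
All terms on the left are nonnegative. Indeed, $T_w\geq2\pi$ by Lemma \ref{fenchel}. By \eqref{vertex}, the white angles at $v\in V_0$ add up to $\pi$ modulo $2\pi$, so $A_v\geq\pi$.

At a boundary vertex $v_j$, the edges run counterclockwise from $e_{j+1}$ to $e_j$. The product of the ratios \eqref{ratio} over the white corners at $v_j$ telescopes to $\gamma_j\lambda_j/\lambda_{j+1}$, where $\gamma_j$ is a nonzero real constant. An empty product is understood to be one. Likewise, the product over the black corners is $\gamma_j'\mu_j/\mu_{j+1}$. For a nowhere vanishing Coulomb gauge, the product over all corners is $-L_j/L_{j+1}$. Hence $\gamma_j\gamma_j'=-1$. Whenever the $\lambda_j(x)$ and $\mu_j(y)$ are nonzero, we define
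$$\alpha_j(x)=\arg\frac{\gamma_j\lambda_j(x)}{\lambda_{j+1}(x)},\qquad\alpha_j'(y)=\arg\frac{\gamma_j'\mu_j(y)}{\mu_{j+1}(y)}.$$
For regular $x$ we have $|\alpha_j(x)|\leq A_{v_j}$. The functions $|\alpha_j|$ are continuous. So \eqref{GB} and its analogue for black faces imply that, for all such $x$ and $y$,
\begin{equation}\label{bound}
\sum_{j=1}^n|\alpha_j(x)|\leq(k-1)\pi,\qquad\sum_{j=1}^n|\alpha_j'(y)|\leq(n-k-1)\pi.
\end{equation}

\begin{thm}\label{embed}
Assume \eqref{hall}, and let $P$ be convex. Then every Coulomb gauge $(x,y)$ with boundary $P$ vanishes nowhere and defines a t-embedding of $(G,\nu)$.
\end{thm}

\begin{proof}
Let $\Theta_j=\arg(-\hat L_j/\hat L_{j+1})\in(0,\pi)$ be the interior angle of $P$ at $z_j$. By \eqref{sides}, the angles $\alpha_j(x)$ and $\alpha_j'(y)$ are defined, and their sum is congruent to $\Theta_j$ modulo $2\pi$. So $\Theta_j\leq|\alpha_j(x)|+|\alpha_j'(y)|$. Together with \eqref{bound}, this yields
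$$(n-2)\pi=\sum_j\Theta_j\leq\sum_j|\alpha_j(x)|+\sum_j|\alpha_j'(y)|\leq(n-2)\pi.$$
Thus all these inequalities are equalities. In particular,
$$\alpha_j(x),\ \alpha_j'(y)\in[0,\pi),\qquad\sum_j\alpha_j(x)=(k-1)\pi,\qquad\sum_j\alpha_j'(y)=(n-k-1)\pi.$$

The functions $\alpha_j$ are therefore continuous on a small open ball $U\subset\HB$ around $x$. Their sum lies in $\pi\mathbb Z$, because $\prod_j\gamma_j\lambda_j/\lambda_{j+1}$ is real. So it equals $(k-1)\pi$ on all of $U$. Let $\tilde x\in U$ be regular. Since $\alpha_j(\tilde x)\leq A_{v_j}$, the identity \eqref{GB} for $\tilde x$ forces
\begin{equation}\label{equal}
T_w=2\pi\quad(w\in W),\qquad A_v=\pi\quad(v\in V_0),\qquad A_{v_j}=\alpha_j(\tilde x)<\pi.
\end{equation}
By the first equality, each white curve is a convex polygon, and its angles $\theta_c$ have a common sign. By the second equality and \eqref{vertex}, the white angles at each interior vertex have a common sign. The white angles at $v_j$ add up to $\alpha_j(\tilde x)$ modulo $2\pi$, so by the third equality they are all positive.

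Let $V^-$ be the set of vertices with a negative white angle. It contains no boundary vertex. If $v\in V^-$, every edge at $v$ lies on a white face whose angles are negative, so all neighbors of $v$ are in $V^-$. As $G$ is connected, $V^-$ is empty. Hence $I_c(\tilde x)>0$ for every white corner $c$.

By density, $I_c\geq0$ on $U$. The function $\operatorname{Im}(\zeta'\bar\zeta)$ on $\C^2$ takes both signs near each of its zeros, and the map in Lemma \ref{linear}(2) is open. Therefore $I_c$ has no zero in $U$. In particular, $x$ itself is regular, it satisfies \eqref{equal}, and its white angles are positive. The same argument applies to $y$ and the black faces.

It follows that $x$ and $y$ vanish nowhere, and that $\phi$ sends the boundary of each face to a positively oriented convex polygon. At each interior vertex, the angles of either color add up to $\pi$. We extend $\phi$ homeomorphically over the edges and faces. The resulting map is a local homeomorphism on the interior of $\Sigma$, and it sends $\partial\Sigma$ bijectively to the boundary of the convex region spanned by $P$. For a point outside the images of the edges, the number of preimages is the winding number of $P$ around it. This number is one inside the region and zero outside. Since $\phi$ is open on the interior of $\Sigma$, it maps this interior injectively into the interior of the region. So $\phi$ is an embedding. The condition on lengths follows from \eqref{omega}.
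\end{proof}

Next, we count the critical points. The following estimate is a form of the maximum principle.

\begin{lem}\label{maximum}
For every Coulomb gauge and every edge $e$, we have $|\omega(e)|\leq4\sum_j|L_j|$.
\end{lem}

\begin{proof}
Suppose first that $x$ and $y$ are real and vanish nowhere, and take $\phi$ real. By \eqref{vertex}, the increments of $\phi$ away from an interior vertex have both signs. So $\phi$ attains its maximum and minimum at boundary vertices, and
$$|\omega(e)|\leq\sum_j|\lambda_j(x)||\mu_j(y)|.$$
By continuity, this holds for all real $x$ and $y$. In general, we apply it to the four pairs formed by the real and imaginary parts of $x$ and $y$.
\end{proof}

\begin{lem}\label{compact}
Let $P_m$ be polygons converging to a polygon $P$, and let $x_m$ be a critical point of $\cE_{P_m}$. Then a subsequence of $x_m$ converges to a critical point of $\cE_P$.
\end{lem}

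\begin{proof}
Let $(x_m,y_m)$ be the Coulomb gauges given by Lemma \ref{critical}. By Lemma \ref{maximum}, we may assume that the maps $\phi_m$ converge to some $\phi:V\to\C$, with $\phi(v_j)=z_j$. Call an edge \emph{collapsed} if its ends have the same image under $\phi$. No boundary edge is collapsed. Let $Y$ be the set of faces, outer faces included, which can be reached from $b(e_n)$ by crossing edges that are not collapsed. Let $J$ be the set of indices $j$ such that one, and hence both, of the faces at $e_j$ lie in $Y$.

Let $D$ be the set of interior edges which separate a face in $Y$ from a face not in $Y$. All of them are collapsed. In the graph $(V,D)$, every interior vertex has even degree. The vertex $v_j$ has odd degree if and only if exactly one of $j$ and $j+1$ belongs to $J$. If there were such a $v_j$, its component in $(V,D)$ would contain a second vertex $v_l$ of odd degree, and we would have $z_j=z_l$. This is impossible. Since $n\in J$, we conclude that $J$ contains all indices.

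If $e$ is not collapsed, then $|y_m(w(e))x_m(b(e))|$ has a finite positive limit. Starting from $x_m(b(e_n))=1$ and moving through $Y$, we find that each $|\lambda_j(x_m)|$ has a finite positive limit. As $\lambda$ is injective, a subsequence of $x_m$ converges to a point of $\cA$ at which no $\lambda_j$ vanishes. This point is critical for $\cE_P$.
\end{proof}

We define
\begin{equation}\label{beta}
\beta(G)=(-1)^k\sum_{S\subseteq\{1,\dots,n\}}(-1)^{|S|}r(S).
\end{equation}
This is Crapo's beta invariant of the matroid of $\lambda_1,\dots,\lambda_n$. By Lemma \ref{linear}, it depends only on $G$. The appendix describes the bases of this matroid in terms of matchings. We recall two classical results.

\begin{thm}[Zaslavsky \cite{Zas}, Crapo \cite{Cra}]\label{ZC}
Let $\lambda_1,\dots,\lambda_n$ be nonzero linear forms which span the dual of a real vector space of dimension $k\geq2$. Let $r$ be their rank function, and let $\beta$ be the right-hand side of \eqref{beta}.
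\begin{enumerate}
\item The complement of the sets $\{\lambda_j=0\}$ in $\{\lambda_n=1\}$ has exactly $\beta$ bounded components.
\item If $\beta=0$, then $\{1,\dots,n\}$ has a partition into nonempty sets $S_1,S_2$ with $r(S_1)+r(S_2)=k$.
\end{enumerate}
\end{thm}

\begin{thm}\label{count}
Assume \eqref{hall}. Then $\beta(G)\geq1$. For every polygon $P$, convex or not, $\cE_P$ has exactly $\beta(G)$ critical points, counted with multiplicity. They are all nondegenerate for $P$ in an open dense set.
\end{thm}

\begin{proof}
By Lemma \ref{compact}, the critical set of $\cE_P$ is a compact analytic subset of an open set in $\C^{k-1}$, so it is finite. Choose small disjoint balls around its points. By Lemma \ref{compact} again, all critical points of $\cE_{P'}$ lie in these balls if $P'$ is close to $P$. By the homotopy invariance of the degree, the total multiplicity in each ball is the same for $P'$ as for $P$. So the total multiplicity is a locally constant function of $P$. The space of polygons is the complement of finitely many complex hyperplanes in $\C^n$, and hence is connected. It contains the flat polygons, for which the total multiplicity is $\beta(G)$ by Proposition \ref{flat} and Theorem \ref{ZC}.

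The numbers $\hat L_1,\dots,\hat L_{n-1}$ can be varied independently, and $d\lambda_1,\dots,d\lambda_{n-1}$ span the cotangent space of $\cA$. So $(P,x)\mapsto d\cE_P(x)$ is a submersion. By Sard's theorem, for almost every $P$ all critical points are nondegenerate. This property is open by Lemma \ref{compact}.

Suppose that $\beta(G)=0$, and take $S_1,S_2$ as in Theorem \ref{ZC}. Then $\lambda(\HB)$ is the direct sum of a subspace supported on $S_1$ and a subspace supported on $S_2$. The same holds for its annihilator $\mu(\HW)$. Let $\HB=\HB^1\oplus\HB^2$ and $\HW=\HW^1\oplus\HW^2$ be the corresponding decompositions. We say that a face has \emph{type $i$} if some function in $\HB^i$ or $\HW^i$ is nonzero on it. Every face has at least one type, by the observation after Lemma \ref{linear}.

If $x\in\HB^i$ and $y\in\HW^{i'}$ with $i\neq i'$, then all $L_j$ vanish, and $\omega=0$ by Lemma \ref{maximum}. Thus a face of type $1$ never shares an edge with a face of type $2$. By connectedness, all faces have one and the same type, say $1$. But for $j\in S_2$, every $x\in\HB^1$ vanishes on $b(e_j)$. This is a contradiction.
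\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
The implication ``i$\Rightarrow$ii'' is clear.

For ``ii$\Rightarrow$iii'', take a t-embedding and its Coulomb gauge $(x,y)$ from Lemma \ref{gauge}. By symmetry, we may assume that $X\subseteq W$. Let $H$ be the plane graph with vertex set $X\cup N(X)$ whose edges are dual to the edges of the faces in $X$. We may assume that $H$ is connected, since otherwise we add the inequalities for its components. Let $m$ be the number of its edges. By Euler's formula, $H$ has $m-|X|-|N(X)|+2$ faces, including the unbounded one.

The corners of $H$ at the vertices in $X$ are exactly the corners of the convex polygons $\phi(w)$, $w\in X$. Their angles are positive and add up to $(m-2|X|)\pi$. Along the boundary walk of a face of $H$, the values of $x$ cancel in the product of the ratios \eqref{ratio}, so this product is real. Hence the angles met along this walk add up to a positive multiple of $\pi$. Summing over the faces of $H$, we get
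$$m-2|X|\geq m-|X|-|N(X)|+2,$$
which is \eqref{hall}.

Finally, assume iii, and let $P$ be convex. By Lemma \ref{gauge}, Lemma \ref{critical} and Theorem \ref{embed}, the t-embeddings with boundary $P$ correspond bijectively to the critical points of $\cE_P$. Theorem \ref{count} now gives both i and the statements on the number of t-embeddings.
\end{proof}

The same proof shows that a nonconvex polygon bounds at most $\beta(G)$ t-embeddings. Our last example shows that it may bound none.

\begin{ex}
Let $n=2m\geq4$, and let $G$ be the wheel with one interior vertex $o$ joined to all $v_j$. Color the triangles containing $e_2,e_4,\dots,e_{2m}$ white. Then \eqref{hall} holds. For $z=\phi(o)$, the equation \eqref{vertex} reads
$$\prod_{i=1}^m(z_{2i}-z)+\rho\prod_{i=1}^m(z_{2i-1}-z)=0,\qquad\rho=\prod_{i=1}^m\frac{\nu(ov_{2i})}{\nu(ov_{2i-1})}.$$
No $z_j$ is a root, so each root gives a Coulomb gauge by Lemma \ref{gauge}. If $P$ is convex, all roots lie inside $P$ and give t-embeddings. The roots are simple for generic $P$, as they are for $z_j=j$. Hence $\beta(G)=m$. For $m=2$ we recover the two solutions in \cite{KLRR}.

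Now let $m=2$, and let $P$ be a simple quadrilateral with interior angle $\Theta_1>\pi$ at $z_1$. In a t-embedding, both angles at $z_1$ are less than $\pi$, so both exceed $\Theta_1-\pi$. As $\rho\to0$, the two roots tend to $z_2$ and $z_4$, and one of these angles would tend to zero. So there is no t-embedding with boundary $P$ when $\rho$ is small.
\end{ex}

\section{Appendix}

Here we prove Lemma \ref{linear}. Let $M$ be the matrix with rows indexed by $W$ and columns indexed by $\hat B$, whose entry is $\kappa(e)$ if the two faces share an edge $e$, and zero otherwise. Then $\HB=\ker M$. Put
$$\partial B=\{b(e_1),\dots,b(e_n)\},\qquad B_0=\hat B\setminus\partial B.$$
Let $D$ be either the empty set, or the set $\{b(e),b(e')\}$ for a white corner $(v,e,e')$. In the second case $D$ has two elements, since two faces share at most one edge. A matching always pairs faces which share an edge.

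We use the following lemma of Kasteleyn; see \cite{Ken}. If a cycle of length $2m$ in $\Gamma$ encloses $p$ vertices of $\Gamma$, then the product of the signs of $\kappa$ along it is $(-1)^{m+1+p}$.

\begin{prop}\label{minor}
Let $B_0\setminus D\subseteq Z\subseteq\hat B\setminus D$ and $|Z|=|W|$. The minor of $M$ with columns $Z$ is nonzero if and only if there is a perfect matching between $W$ and $Z$.
\end{prop}

\begin{proof}
The nonzero terms of the determinant correspond to the perfect matchings. We show that they have a common sign. Two matchings differ along disjoint alternating cycles. These cycles lie in $\Gamma$, because an outer face has only one neighbor. Draw one of them, of length $2m$, as a simple closed curve in the interior of $\Sigma$. The closure of a face not on the cycle is disjoint from this curve. Hence no face in $\partial B$ is enclosed. The two faces in $D$, if there are any, contain $v$, so both or neither of them are enclosed. The remaining enclosed faces are matched among themselves. Thus $p$ is even, and the product of the signs along the cycle is $(-1)^{m+1}$. Switching the matching along the cycle also multiplies the sign of the permutation by $(-1)^{m+1}$. So the sign of the term is unchanged.
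\end{proof}

\begin{proof}[Proof of Lemma \ref{linear}]
Consider the bipartite graph formed by $W$ and $\hat B\setminus D$. By \eqref{hall} and Hall's theorem, it has a matching which covers $W$. For $X\subseteq B_0$ we have $N(X)\subseteq W$, so it also has a matching which covers $B_0\setminus D$. The Mendelsohn--Dulmage theorem \cite{MD} says that if a subset of one side of a bipartite graph and a subset of the other side can each be covered by a matching, then a single matching covers both. We obtain a perfect matching between $W$ and a set $Z$ as in Proposition \ref{minor}. Therefore $M$ has rank $|W|$, and the restriction map
$$\HB\to\C^{\hat B\setminus Z}$$
is an isomorphism. For $D=\emptyset$ we have $\hat B\setminus Z\subseteq\partial B$, which proves the first statement. For $D=\{b(e),b(e')\}$ we have $D\subseteq\hat B\setminus Z$, which proves the second.

Let $J$ be a set of $k$ indices. The forms $\{\lambda_j\}_{j\in J}$ are independent if and only if the faces $b(e_j)$, $j\in J$, are distinct and the minor of $M$ on the remaining columns is nonzero. By Proposition \ref{minor} with $D=\emptyset$, the latter means that $W$ has a perfect matching with $\hat B\setminus\{b(e_j):j\in J\}$. This condition involves only $G$. Since $r(S)$ is the maximum of $|S\cap J|$ over these bases $J$, the third statement follows. The proof for $\HW$ is obtained by exchanging the colors.
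\end{proof}

\end{document}
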